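# Split lists, the reaping number, and Kunen's problem under CH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kunen asked whether a uniform ultrafilter on $\omega_1$ can be generated by fewer than $2^{\aleph_1}$ sets. We show that under the continuum hypothesis it cannot, whatever the value of $2^{\aleph_1}$. More generally, $2^\nu=\nu^+$ implies $\mathfrak r(\nu^+)=\mathfrak u(\nu^+)=2^{\nu^+}$ for every infinite cardinal $\nu$. In ZFC we prove that $\mathfrak r(\aleph_1)$ is the density of $([\omega_1]^{\aleph_1},\subseteq)$, and that $\mathfrak d(\kappa)\le\mathfrak r(\kappa)$ for every regular uncountable $\kappa$. The last result answers a question of Raghavan and Shelah.

## 1. Introduction

Throughout, $\kappa$ is a regular uncountable cardinal, so $[\kappa]^\kappa$ is the family of unbounded subsets of $\kappa$. A set $X$ *splits* $A$ if $|A\cap X|=|A\setminus X|=\kappa$. A family $\mathcal F\subseteq[\kappa]^\kappa$ is *unreaped* if no single set splits all its members. It is *almost disjoint* if distinct members have bounded intersection. We study the following cardinals.

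- $\mathfrak r(\kappa)$ is the least size of an unreaped family.
- $\mathfrak u(\kappa)$ is the least size of a base of a uniform ultrafilter on $\kappa$.
- $\mathfrak d(\kappa)$ is the least size of a family cofinal in ${}^\kappa\kappa$ under eventual domination.
- $\operatorname{dens}(\kappa)$ is the least size of a family $\mathcal F\subseteq[\kappa]^\kappa$ such that every unbounded subset of $\kappa$ includes a member of $\mathcal F$.

It is standard that $\kappa<\mathfrak d(\kappa)$, that $\kappa<\mathfrak r(\kappa)\le\mathfrak u(\kappa)\le2^\kappa$, and that $\mathfrak r(\kappa)\le\operatorname{dens}(\kappa)$.

### Previous results

Kunen's problem asks whether $\mathfrak u(\aleph_1)<2^{\aleph_1}$ is consistent [3, Question 1.1]. Raghavan and Shelah ask the same about $\mathfrak r(\aleph_1)$ [10, Question 16].

Relative to large cardinals, $\mathfrak u(\kappa)<2^\kappa$ is known to be consistent in the following cases:

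- $\kappa$ supercompact (Carlson, unpublished; see [3, 4]);
- $\kappa=\aleph_{\omega+1}$ and $\kappa=2^{\aleph_0}$ (Raghavan and Shelah [11]);
- $\kappa=\aleph_n$ for $3\le n<\omega$ (Eshkol [5]).

In the other direction, Benhamou, Moore and Serafin [3] gave several models in which every uniform ultrafilter on $\omega_1$ has maximal Tukey type, and hence character $2^{\aleph_1}$. To my knowledge, it was not known whether CH implies $\mathfrak u(\aleph_1)=2^{\aleph_1}$.

As for lower bounds in ZFC, Raghavan and Shelah [10] used Shelah's revised GCH to prove $\mathfrak d(\kappa)\le\mathfrak r(\kappa)$ for $\kappa\ge\beth_\omega$. They asked whether this holds for smaller $\kappa$, in particular for $\aleph_n$ with $1\le n<\omega$ [10, Question 15]. Fischer and Soukup [6] proved $\mathfrak d(\kappa)\le\operatorname{cf}([\mathfrak r(\kappa)]^{\omega})$. They also proved $\mathfrak d(\kappa)\le\mathfrak r(\kappa)$ when $\mathfrak r(\kappa)<\mathfrak b(\kappa)^{+\kappa}$ or $\operatorname{cf}(\mathfrak r(\kappa))\le\kappa$. Here $\mathfrak b(\kappa)$ is the bounding number.

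### New results

**Theorem A.** Let $\kappa=\nu^+$. Then $\mathfrak r(\kappa)=\mathfrak u(\kappa)=2^\kappa$ in each of the following cases:

1. $2^\nu=\kappa$;
2. $\nu$ is regular and $2^\nu<\min\{2^\kappa,\kappa^{+\kappa}\}$.

In particular, CH implies that every uniform ultrafilter on $\omega_1$ has character $2^{\aleph_1}$. So does the weaker hypothesis $2^{\aleph_0}<\min\{2^{\aleph_1},\aleph_{\omega_1}\}$.

**Theorem B (ZFC).**

1. $\mathfrak r(\aleph_1)=\operatorname{dens}(\aleph_1)$.
2. If $\kappa$ is the successor of a regular cardinal, then every almost disjoint family in $[\kappa]^\kappa$ has size at most $\mathfrak r(\kappa)$.

**Theorem C (ZFC).** $\mathfrak d(\kappa)\le\mathfrak r(\kappa)$ for every regular uncountable $\kappa$.

Theorem C answers [10, Question 15] in full. Theorem A settles Kunen's problem under CH. It does not settle the problem when $2^{\aleph_0}=2^{\aleph_1}$ or $2^{\aleph_0}\ge\aleph_{\omega_1}$. Section 7 shows that the conclusion about $\mathfrak r$ in Theorem A does need a hypothesis on cardinal arithmetic.

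### Method and credit

The list viewpoint comes from the split principles of Fuchs and Minden [7]. They read a splitting family as the *rows* $\{\alpha:\delta\in s_\alpha\}$ of a *list* $\langle s_\alpha:\alpha<\kappa\rangle$, and work with the *columns* $s_\alpha$. They single out thin lists, whose columns have few initial segments, and they transfer lists along maps that collapse intervals.

A split list may use different rows for different sets, whereas the reaping number asks for one set that splits them all. We first build a list whose rows handle a given family. We then obtain a single splitting set by selecting one row in each column. In Section 3 the selection depends on an interval collapse. In Sections 4 and 6 it is the first row at which a certain bound fails, and a weak form of thinness lets us control that row.

Several other ideas are borrowed.

- The passage from $\mathfrak u$ to $\mathfrak r$ in Section 3 follows Aubrey's theorem $\min\{\mathfrak u,\mathfrak d\}\le\mathfrak r$ [1].
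- Proposition 3.3 is related to Ketonen's theorem that ultrafilters on $\omega$ of character below $\mathfrak d$ are P-points [9].
- Reading a colour from a partition into stationary sets is familiar from Todorcevic [12].
- The coding in Section 5 is in the spirit of Jech and Prikry [8], and Lemma 5.2 is due to Baumgartner [2].

## 2. Conventions

A *tail* of $A\in[\kappa]^\kappa$ is a set $A\setminus\beta$ with $\beta<\kappa$. If $\mathcal F$ is closed under tails, then $X$ splits every member of $\mathcal F$ as soon as both $X$ and $\kappa\setminus X$ meet every member.

A *base* of an ultrafilter $U$ is a family $\mathcal B\subseteq U$ such that every member of $U$ includes a member of $\mathcal B$. A set belongs to $U$ if and only if it meets every member of $\mathcal B$.

"Pigeonhole" refers to the fact that a function on an unbounded subset of $\kappa$ with fewer than $\kappa$ values is constant on an unbounded set.

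There is a family of $\mathfrak d(\kappa)$ functions such that every $x\in{}^\kappa\kappa$ is *everywhere* strictly below one of them. Namely, take the functions $\alpha\mapsto\max\{h(\alpha),\beta\}+1$, where $h$ ranges over a dominating family and $\beta<\kappa$.

## 3. Proof of Theorem C

A *collapse* is a nondecreasing surjection $\pi:\kappa\to\kappa$. Its fibres are bounded intervals. If $U$ is a uniform ultrafilter with base $\mathcal B$, then
$$\pi_*U=\{Z\subseteq\kappa:\pi^{-1}[Z]\in U\}$$
is a uniform ultrafilter with base $\{\pi[B]:B\in\mathcal B\}$.

**Lemma 3.1.** Let $\mathcal S$ be a collection of fewer than $\mathfrak d(\kappa)$ nonempty countable subfamilies of $[\kappa]^\kappa$. There is a collapse $\pi$ such that $\bigcap_{A\in S}\pi[A]$ is unbounded for every $S\in\mathcal S$.

*Proof.* For $S\in\mathcal S$ put
$$g_S(\alpha)=\sup\{\min(A\setminus\alpha):A\in S\}<\kappa.$$
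These functions do not form a dominating family. So there is $h\in{}^\kappa\kappa$ such that, for each $S$, we have $g_S(\alpha)<h(\alpha)$ for unboundedly many $\alpha$.

Let $\langle\delta_\xi:\xi<\kappa\rangle$ be the increasing enumeration of the club $\{\delta:h[\delta]\subseteq\delta\}$, so that $\delta_0=0$. Put $\pi(\alpha)=\xi$ when $\delta_\xi\le\alpha<\delta_{\xi+1}$. If $g_S(\alpha)<h(\alpha)$ and $A\in S$, then
$$\alpha\le\min(A\setminus\alpha)<h(\alpha)<\delta_{\pi(\alpha)+1}.$$
Hence $\pi(\alpha)\in\pi[A]$ for all $A\in S$. ∎

The next lemma is standard.

**Lemma 3.2.** If $\mathcal B$ is a base of a countably complete uniform ultrafilter $U$ on $\kappa$, then $|\mathcal B|\ge\mathfrak d(\kappa)$.

*Proof.* Call $f\in{}^\kappa\kappa$ *$U$-unbounded* if $\{\alpha:f(\alpha)>\gamma\}\in U$ for all $\gamma<\kappa$. The identity is $U$-unbounded. Since $<_U$ is well founded, there is a $<_U$-minimal $U$-unbounded function $f$.

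Let $C$ be a club. The function $\alpha\mapsto\sup(C\cap f(\alpha))$ is $U$-unbounded, and its value is less than $f(\alpha)$ whenever $0<f(\alpha)\notin C$. By minimality, $f^{-1}[C]\in U$.

For $B\in\mathcal B$ the set $f[B]$ is unbounded, so we may put $g_B(\beta)=\min(f[B]\setminus(\beta+1))$. Given $h\in{}^\kappa\kappa$, choose $B\in\mathcal B$ with $f[B]\subseteq\{\delta:h[\delta]\subseteq\delta\}$. Then $h(\beta)<g_B(\beta)$ for all $\beta$. So $\{g_B:B\in\mathcal B\}$ is dominating. ∎

**Proposition 3.3.** $\mathfrak d(\kappa)\le\mathfrak u(\kappa)$.

*Proof.* Suppose that $U$ is a uniform ultrafilter with a base $\mathcal B$ of size less than $\mathfrak d(\kappa)$. By Lemma 3.2, $U$ is countably incomplete. So there is $m:\kappa\to\omega$ such that
$$L_k=\{\alpha:k<m(\alpha)\}\in U\qquad\text{for all }k<\omega.$$
For each $B\in\mathcal B$, pigeonhole gives $k_B<\omega$ such that
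$$B^-=\{\alpha\in B:m(\alpha)\le k_B\}$$
is unbounded. Thus the $L_k$ are the rows of a list, and every row with $k\ge k_B$ splits $B$.

Apply Lemma 3.1 to the countable families
$$S_{B,C}=\{B^-,C\}\cup\{B\cap L_k:k<\omega\}\qquad(B,C\in\mathcal B)$$
to obtain a collapse $\pi$. The uniform ultrafilter $\pi_*U$ also has a base of size less than $\mathfrak d(\kappa)$, so it too is countably incomplete. Hence there is $n:\kappa\to\omega$ such that $\{\alpha:n(\pi(\alpha))\ge k\}\in U$ for all $k<\omega$. Put
$$X=\{\alpha<\kappa:n(\pi(\alpha))<m(\alpha)\}.$$

Let $B\in\mathcal B$. Choose $C\in\mathcal B$ on which $n\circ\pi\ge k_B$, and choose $\xi\in\bigcap_{A\in S_{B,C}}\pi[A]$. Since $\xi\in\pi[C]$, we have $n(\xi)\ge k_B$.

The fibre $\pi^{-1}\{\xi\}$ contains a point of $B\cap L_{n(\xi)}$, and this point is in $X$. The fibre also contains a point $\alpha\in B^-$. For this point $m(\alpha)\le k_B\le n(\xi)$, so $\alpha\notin X$.

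Thus both $X$ and $\kappa\setminus X$ meet every member of $\mathcal B$, so both belong to $U$. This is a contradiction. ∎

**Proof of Theorem C.** Suppose that $\mathcal F$ is unreaped and $|\mathcal F|<\mathfrak d(\kappa)$. Apply Lemma 3.1 to the nonempty finite subfamilies of $\mathcal F$ to obtain a collapse $\pi$. The tails of the sets $\pi[A]$, for $A\in\mathcal F$, then generate a uniform filter $U$ with a base of size at most $|\mathcal F|\cdot\kappa<\mathfrak d(\kappa)$.

Let $Z\subseteq\kappa$. Some $A\in\mathcal F$ is not split by $\pi^{-1}[Z]$, so a tail of $A$ lies inside $\pi^{-1}[Z]$ or inside its complement. Therefore a tail of $\pi[A]$ lies inside $Z$ or inside $\kappa\setminus Z$. So $U$ is an ultrafilter, contradicting Proposition 3.3. ∎

## 4. From unbounded functions to splitting sets

In Sections 4–6, $\kappa=\nu^+$ and $\mu\ge\kappa$ is a cardinal. Fix injections $e_\alpha:\alpha\to\nu$ for $\alpha<\kappa$. For $\gamma<\nu$ put
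$$R(\alpha,\gamma)=\{\xi<\alpha:e_\alpha(\xi)<\gamma\}.$$
This set has size less than $\nu$.

A function $f:\kappa\to\nu$ is *bounded on* $Z$ if $f[Z]\subseteq\gamma$ for some $\gamma<\nu$. Consider the following statement.

> $(G_\mu)$ For every $\mathcal Z\subseteq[\kappa]^\kappa$ with $|\mathcal Z|\le\mu$, there is $f:\kappa\to\nu$ that is bounded on no member of $\mathcal Z$.

For regular $\nu$, we show that three successive applications of $(G_\mu)$ produce a set splitting any $\mu$ given sets. The first application gives a list with small columns, each of whose rows meets each given set unboundedly.

**Lemma 4.1.** Assume $(G_\mu)$. Let $\mathcal F\subseteq[\kappa]^\kappa$ have size at most $\mu$, and let $W$ be a set of size $\kappa$. There are $s_\alpha\in[W]^{<\nu}$, for $\alpha<\kappa$, such that $\{\alpha\in A:w\in s_\alpha\}$ is unbounded for all $A\in\mathcal F$ and $w\in W$.

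*Proof.* We may assume $W=\kappa$. For $A\in\mathcal F$ and $\delta<\kappa$, pigeonhole gives $\gamma_{A,\delta}<\nu$ such that
$$Z_{A,\delta}=\{\alpha\in A:\alpha>\delta\text{ and }e_\alpha(\delta)=\gamma_{A,\delta}\}$$
is unbounded. By $(G_\mu)$, choose $g:\kappa\to\nu$ that is bounded on no tail of any $Z_{A,\delta}$. Put $s_\alpha=R(\alpha,g(\alpha))$. Unboundedly many $\alpha\in Z_{A,\delta}$ satisfy $g(\alpha)>\gamma_{A,\delta}$, and for these $\alpha$ we have $\delta\in s_\alpha$. ∎

When $\nu=\omega$ the columns are finite, so this list is thin in the sense of [7]. The next lemma is the consequence of thinness that we need. It holds for every regular $\nu$.

**Lemma 4.2.** Let $\nu$ be regular, and let $s_\alpha\in[\kappa]^{<\nu}$ for $\alpha<\kappa$. Suppose that $A\subseteq\kappa$ and that $\{\alpha\in A:\delta\in s_\alpha\}$ is unbounded for every $\delta<\kappa$. Let $S\subseteq\{\delta<\kappa:\operatorname{cf}\delta=\nu\}$ be stationary. Then there are $R\in[\kappa]^{<\nu}$ and a stationary $T\subseteq S$ such that
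$$\{\alpha\in A:\delta\in s_\alpha\text{ and }s_\alpha\cap\delta\subseteq R\}$$
is unbounded for every $\delta\in T$.

*Proof.* Since $\nu$ is regular, for each $\eta<\kappa$ every member of $[\eta]^{<\nu}$ is included in $R(\eta,\gamma)$ for some $\gamma<\nu$.

Fix $\delta\in S$. By this observation and pigeonhole, there is $\gamma_\delta<\nu$ such that unboundedly many $\alpha\in A$ satisfy $\delta\in s_\alpha$ and $s_\alpha\cap\delta\subseteq R(\delta,\gamma_\delta)$. Since $\operatorname{cf}\delta=\nu$, the set $R(\delta,\gamma_\delta)$ is bounded in $\delta$. So there are $\eta_\delta<\delta$ and $\gamma'_\delta<\nu$ with
$$R(\delta,\gamma_\delta)\subseteq R(\eta_\delta,\gamma'_\delta).$$
By Fodor's lemma and the $\kappa$-completeness of the club filter, $(\eta_\delta,\gamma'_\delta)$ has a constant value $(\eta,\gamma')$ on a stationary $T\subseteq S$. Take $R=R(\eta,\gamma')$. ∎

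**Theorem 4.3.** Let $\nu$ be regular and assume $(G_\mu)$. For every $\mathcal F\subseteq[\kappa]^\kappa$ of size at most $\mu$, some set splits every member of $\mathcal F$. Consequently $(G_{\mathfrak r(\kappa)})$ fails.

*Proof.* We may assume that $\mathcal F$ is closed under tails. Let $\langle s_\alpha:\alpha<\kappa\rangle$ be given by Lemma 4.1 with $W=\kappa$. Fix disjoint stationary sets $S_0,S_1\subseteq\{\delta<\kappa:\operatorname{cf}\delta=\nu\}$.

For each pair $p=(A,j)\in\mathcal F\times2$, apply Lemma 4.2 to $A$ and $S_j$. This gives $R_p\in[\kappa]^{<\nu}$ and a stationary $T_p\subseteq S_j$ such that
$$A_{p,\delta}=\{\alpha\in A:\delta\in s_\alpha\text{ and }s_\alpha\cap\delta\subseteq R_p\}$$
is unbounded for every $\delta\in T_p$.

There are at most $\mu$ sets $A_{p,\delta}$. By $(G_\mu)$, choose $m:\kappa\to\nu$ that is bounded on none of them. For each $p$, each $\gamma<\nu$ and each $\delta\in T_p$, choose
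$$\alpha(p,\gamma,\delta)\in A_{p,\delta}\quad\text{with}\quad m(\alpha(p,\gamma,\delta))>\gamma.$$
By pigeonhole, there is an unbounded $Z_{p,\gamma}\subseteq T_p$ on which the map $\delta\mapsto m(\alpha(p,\gamma,\delta))$ has a constant value $k_{p,\gamma}$.

There are at most $\mu$ sets $Z_{p,\gamma}$. By $(G_\mu)$, choose $f:\kappa\to\nu$ that is bounded on none of them. Define a partial function $\sigma$ on $\kappa$ by
$$\sigma(\alpha)=\min\{\xi\in s_\alpha:f(\xi)>m(\alpha)\},$$
whenever this set is nonempty. The sets $X_0=\sigma^{-1}[S_0]$ and $X_1=\sigma^{-1}[S_1]$ are disjoint.

We claim that $A\cap X_j\ne\emptyset$ for every $p=(A,j)$. Let $\gamma=\sup f[R_p]$. Then $\gamma<\nu$, because $\nu$ is regular. Choose $\delta\in Z_{p,\gamma}$ with $f(\delta)>k_{p,\gamma}$, and let $\alpha=\alpha(p,\gamma,\delta)\in A$. Then:

- $\delta\in s_\alpha$ and $f(\delta)>k_{p,\gamma}=m(\alpha)$;
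- every $\xi\in s_\alpha\cap\delta$ lies in $R_p$, so $f(\xi)\le\gamma<m(\alpha)$.

Hence $\sigma(\alpha)=\delta\in S_j$, which proves the claim. Since $\mathcal F$ is closed under tails, $X_0$ splits every member of $\mathcal F$. ∎

## 5. Proof of Theorem B, and of Theorem A for regular $\nu$

Fix an everywhere dominating family $\mathcal D\subseteq{}^\kappa\kappa$ of size $\mathfrak d(\kappa)$, as in Section 2. For $X\in[\kappa]^\kappa$ with increasing enumeration $x:\kappa\to X$, choose $h_X\in\mathcal D$ everywhere strictly above $x$. Define $f_X:\kappa\to\nu$ by
$$f_X(\alpha)=e_{h_X(\alpha)}(x(\alpha)).$$

**Proof of Theorem B(1).** Let $\nu=\omega$ and $\mu=\mathfrak r(\aleph_1)$. We must show $\operatorname{dens}(\aleph_1)\le\mu$. By Theorem 4.3 there is a family $\mathcal Z$ of at most $\mu$ uncountable sets such that every $f:\omega_1\to\omega$ takes only finitely many values on some member of $\mathcal Z$.

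For each uncountable $Z\subseteq\omega_1$, copy onto $Z$ an unreaped family of size $\mu$ that is closed under tails. This gives a family $\mathcal F_Z$ of $\mu$ uncountable subsets of $Z$ such that every subset of $\omega_1$ includes, or is disjoint from, some member of $\mathcal F_Z$. Enlarging $\mathcal Z$ in $\omega$ steps, we may assume that $\mathcal F_Z\subseteq\mathcal Z$ for all $Z\in\mathcal Z$. We still have $|\mathcal Z|\le\mu$.

Now every $f:\omega_1\to\omega$ is constant on some member of $\mathcal Z$. To see this, choose $Z\in\mathcal Z$ with $f[Z]$ finite and of least size, and let $n\in f[Z]$. By minimality, no member of $\mathcal F_Z$ is disjoint from $f^{-1}\{n\}$. So some member of $\mathcal F_Z$ is included in $f^{-1}\{n\}$.

Let $X\subseteq\omega_1$ be uncountable, with increasing enumeration $x$. Choose $Z\in\mathcal Z$ on which $f_X$ has a constant value $n$. Then
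$$x[Z]=\{e_{h_X(\alpha)}^{-1}(n):\alpha\in Z\}$$
is an uncountable subset of $X$ determined by the triple $(h_X,Z,n)\in\mathcal D\times\mathcal Z\times\omega$. By Theorem C there are at most $\mu$ such triples. ∎

A *slalom* is a function $P$ from an unbounded subset of $\kappa$ into $[\nu]^{<\nu}$. A function $f:\kappa\to\nu$ *escapes* $P$ if $f(\alpha)\notin P(\alpha)$ for some $\alpha\in\operatorname{dom}P$. In the next two lemmas $\nu$ may be singular.

**Lemma 5.1.** Suppose that $\mathfrak d(\kappa)\le\mu$ and that there is an almost disjoint family $\mathcal A\subseteq[\kappa]^\kappa$ of size $\mu^+$. Then for every family of at most $\mu$ slaloms, some $f:\kappa\to\nu$ escapes them all. In particular, $(G_\mu)$ holds.

*Proof.* Passing to a subfamily of size $\mu^+$, we may assume that $h_X$ is the same function $h$ for all $X\in\mathcal A$.

Let $P$ be a slalom. We claim that $f_X$ fails to escape $P$ for fewer than $\nu$ sets $X\in\mathcal A$. Suppose there were $\nu$ such sets. Choose $\alpha\in\operatorname{dom}P$ above all their pairwise intersections. The $\alpha$-th elements of these sets are all at least $\alpha$, so they are pairwise distinct. Since $e_{h(\alpha)}$ is injective, the values $f_X(\alpha)$ are $\nu$ distinct members of $P(\alpha)$. This contradicts $|P(\alpha)|<\nu$.

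So $\mu$ slaloms rule out at most $\mu$ members of $\mathcal A$, and $f_X$ is as required for any other member $X$. To obtain $(G_\mu)$, use the slaloms with domain $Z\in\mathcal Z$ and constant value $\gamma<\nu$. ∎

**Proof of Theorem B(2).** Let $\mu=\mathfrak r(\kappa)$. If there were an almost disjoint family of size $\mu^+$, then Theorem C and Lemma 5.1 would give $(G_\mu)$. This contradicts Theorem 4.3. ∎

**Lemma 5.2** (Baumgartner [2]). Suppose that $2^\nu<\kappa^{+\kappa}$, and that $\lambda$ is regular with $2^\nu<\lambda\le2^\kappa$. Then there is an almost disjoint family in $[\kappa]^\kappa$ of size $\lambda$.

*Proof.* Let $\rho$ be the least cardinal that has $\lambda$ subsets of size $\kappa$ whose pairwise intersections have size less than $\kappa$. The cofinal branches of the tree ${}^{<\kappa}2$ show that $\rho\le2^\nu$.

Suppose $\rho>\kappa$. Since $\rho<\kappa^{+\kappa}$, we have $\operatorname{cf}\rho\ne\kappa$. So each of the $\lambda$ sets has $\kappa$ elements below some $\eta<\rho$. Since $\lambda$ is regular and larger than $\rho$, a single $\eta$ works for $\lambda$ of the sets. Their intersections with $\eta$ contradict the minimality of $\rho$. Hence $\rho=\kappa$. ∎

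**Proof of Theorem A for regular $\nu$.** Here case 1 is a special instance of case 2, so assume case 2. Suppose $\mathfrak r(\kappa)<2^\kappa$. Then $\lambda=\max\{\mathfrak r(\kappa),2^\nu\}^+$ is at most $2^\kappa$. Lemma 5.2 gives an almost disjoint family of size $\lambda>\mathfrak r(\kappa)$, contradicting Theorem B(2). ∎

## 6. Proof of Theorem A for singular $\nu$

Let $\nu$ be singular and $2^\nu=\kappa$. Suppose that $\mu=\mathfrak r(\kappa)<2^\kappa$. By Lemma 5.2 there is an almost disjoint family of size $\mu^+$, and by Theorem C we have $\mathfrak d(\kappa)\le\mu$. So the conclusions of Lemma 5.1 hold, including $(G_\mu)$.

Let $\mathcal F$ be an unreaped family of size $\mu$ that is closed under tails. We reach a contradiction by splitting all its members. Fix disjoint sets $S_0,S_1$ of limit ordinals below $\kappa$ such that $\{\delta\in S_j:\operatorname{cf}\delta=\theta\}$ is stationary for each $j<2$ and each infinite regular $\theta<\nu$.

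**The first list.** The set $[\kappa]^{\operatorname{cf}\nu}$ has size $\kappa$. Apply Lemma 4.1 to $\mathcal F$ with this set as $W$, and replace each column by its union. This gives $s_\alpha\in[\kappa]^{<\nu}$ such that $\{\alpha\in A:w\subseteq s_\alpha\}$ is unbounded for all $A\in\mathcal F$ and $w\in[\kappa]^{\operatorname{cf}\nu}$.

Fix $p=(A,j)\in\mathcal F\times2$. Let $T'_p$ be the set of $\delta\in S_j$ such that unboundedly many $\alpha\in A$ satisfy
$$\delta\in s_\alpha\quad\text{and}\quad|s_\alpha|<\operatorname{cf}\delta.$$

We check that $T'_p$ is stationary. Given a club $E$, choose $w\subseteq E\cap S_j$ of size $\operatorname{cf}\nu$ such that the cofinalities of its elements are unbounded in $\nu$. By pigeonhole, there is a cardinal $\tau<\nu$ such that unboundedly many $\alpha\in A$ satisfy $w\subseteq s_\alpha$ and $|s_\alpha|=\tau$. Any $\delta\in w$ of cofinality above $\tau$ lies in $E\cap T'_p$.

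For $\delta\in T'_p$ and each witnessing $\alpha$, the set $s_\alpha\cap\delta$ is bounded in $\delta$. By pigeonhole, one bound below $\delta$ works for unboundedly many of these $\alpha$. Fodor's lemma now gives $\eta_p<\kappa$ and a stationary $T_p\subseteq T'_p$ such that
$$A_{p,\delta}=\{\alpha\in A:\delta\in s_\alpha\text{ and }s_\alpha\cap\delta\subseteq\eta_p\}$$
is unbounded for every $\delta\in T_p$.

**The second list.** The set $W=\bigcup_{\eta<\kappa}{}^\eta\nu$ has size $\kappa$. Apply Lemma 4.1 to this $W$ and the family of all the sets $A_{p,\delta}$, obtaining columns $m_\alpha\in[W]^{<\nu}$. For each $p$, each $t\in W$ and each $\delta\in T_p$, choose
$$\alpha(p,t,\delta)\in A_{p,\delta}\quad\text{with}\quad t\in m_{\alpha(p,t,\delta)}.$$
For $\alpha,\xi<\kappa$ put
$$M_\alpha(\xi)=\{t(\xi):t\in m_\alpha\text{ and }\xi\in\operatorname{dom}t\}\in[\nu]^{<\nu}.$$

**The splitting set.** For each $p$ and $t\in W$, define a slalom with domain $T_p$ by
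$$P_{p,t}(\delta)=M_{\alpha(p,t,\delta)}(\delta).$$
There are at most $\mu$ of these, so by Lemma 5.1 some $f:\kappa\to\nu$ escapes them all. Put
$$\sigma(\alpha)=\min\{\xi\in s_\alpha:f(\xi)\notin M_\alpha(\xi)\}$$
whenever this set is nonempty, and let $X_j=\sigma^{-1}[S_j]$ for $j<2$.

Given $p=(A,j)$, let $t=f\restriction\eta_p$. Choose $\delta\in T_p$ with $f(\delta)\notin P_{p,t}(\delta)$, and let $\alpha=\alpha(p,t,\delta)\in A$. Then $\delta\in s_\alpha$ and $f(\delta)\notin M_\alpha(\delta)$. Every $\xi\in s_\alpha\cap\delta$ is below $\eta_p$, so $f(\xi)=t(\xi)\in M_\alpha(\xi)$. Hence $\sigma(\alpha)=\delta\in S_j$.

Thus the disjoint sets $X_0$ and $X_1$ both meet every member of $\mathcal F$. So $X_0$ splits every member of $\mathcal F$, a contradiction. This completes the proof of Theorem A. ∎

## 7. The role of cardinal arithmetic

The hypothesis $2^\nu<2^\kappa$ cannot be dropped from Theorem A(2). This follows from a standard property of Cohen forcing, which also gives a positive answer to the first half of [10, Question 16].

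**Proposition 7.1.** After adding $\aleph_\omega$ Cohen reals to a model of GCH,
$$\mathfrak r(\aleph_1)\le\aleph_\omega<\aleph_{\omega+1}=2^{\aleph_0}=2^{\aleph_1}.$$

*Proof.* Let $G\subseteq\operatorname{Fn}(\aleph_\omega,2)$ be generic, and let $G_n=G\cap\operatorname{Fn}(\aleph_n,2)$. The cardinal arithmetic in $V[G]$ is standard. If $X=\dot X^G\subseteq\omega_1$, then $X=\bigcup_{n<\omega}X_n$, where
$$X_n=\{\alpha:\exists p\in G_n\ (p\Vdash\check\alpha\in\dot X)\}\in V[G_n].$$
If $X$ is uncountable, then so is some $X_n$. Each $V[G_n]$ has fewer than $\aleph_\omega$ subsets of $\omega_1$. Hence $\mathfrak r(\aleph_1)\le\operatorname{dens}(\aleph_1)\le\aleph_\omega$ in $V[G]$. ∎

Kunen's problem without any hypothesis on cardinal arithmetic is not decided here. By Theorems A, B and C, a model of $\mathfrak u(\aleph_1)<2^{\aleph_1}$ would have to satisfy
$$\mathfrak d(\aleph_1)\le\operatorname{dens}(\aleph_1)<2^{\aleph_1},$$
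together with either $2^{\aleph_0}=2^{\aleph_1}$ or $2^{\aleph_0}\ge\aleph_{\omega_1}$.
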